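# The exact price of subquadratic memory in online estimation, with application to stochastic Newton algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic Newton algorithms store a $d\times d$ matrix, stochastic gradient algorithms store a vector, and both can be asymptotically efficient. This paper determines what the matrix is worth when the sample size is proportional to $d$. For generalized linear models with Gaussian design, we compute the exact limiting risk of the best one-pass algorithm with $o(d^2)$ bits of memory and unlimited computation. This risk is given by a scalar differential equation and is attained by a gradient algorithm with $O(d\ln d)$ bits. In linear regression, the Newton matrix saves $d(\ln(1/\varepsilon)-1+\varepsilon)+o(d)$ observations at risk $\varepsilon$. For the perceptron, subquadratic memory asymptotically doubles the error. For phase retrieval, it prevents any recovery from $O(d)$ observations. We also show that the Kaczmarz method has the optimal exponent in noiseless regression.

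## 1 Introduction

We study the online estimation of the minimizer $\theta\in\mathbb R^d$ of a function $G(h)=\mathbb E[g(X,h)]$ from independent copies $X_1,X_2,\dots$ of $X$. The usual recursions have the form
$$\theta_n=\theta_{n-1}-\nu_nA_{n-1}\nabla_hg(X_n,\theta_{n-1}).$$
Taking $A_n=I_d$ gives the stochastic gradient algorithm, which becomes asymptotically efficient after averaging (Polyak and Juditsky, 1992). Stochastic Newton algorithms take for $A_n$ an estimate of the inverse Hessian (Bercu et al., 2020). Godichon-Baggioni, Lu and Portier (2024) construct such an estimate for general smooth objectives, and Godichon-Baggioni, Portier and Sallé (2026) reduce its running time. These methods store $d^2$ numbers. Limited-memory and sketched variants aim to keep their benefit with less (Byrd et al., 2016; Luo et al., 2016).

Asymptotic efficiency in fixed dimension cannot measure this benefit, since averaging already achieves it. We therefore let $n/d\to\alpha$ and ask: *what is the smallest risk of a one-pass algorithm that cannot store a matrix?*

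Two lines of work bear on this question. In statistical physics, Kinouchi and Caticha (1992) and Opper (1996) derived optimal learning curves for restricted families of update rules, and Manoel et al. (2017) derived the curves of streaming Bayesian approximations for product priors. Celentano et al. (2020) proved optimality results within a class of full-batch first-order methods. None of these results constrains an arbitrary use of the memory.

Memory lower bounds in the tradition of Raz (2016) do cover arbitrary algorithms, but they give orders of magnitude. For essentially noiseless Gaussian regression at accuracy $\epsilon$, Sharan et al. (2019) proved that $d^2/4$ bits force $\Omega(d\ln\ln(1/\epsilon))$ observations for small $\epsilon$. They asked whether the Kaczmarz method is optimal. OpenAI (2026a,b) obtained the order $d\ln(1/\epsilon)$, with the explicit bound $2^{-16}d\log_2(1/\epsilon)$ for $o(d^2)$ bits and success probability $2/3$.

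We prove that the learning curves of statistical physics are the exact limits for **all** algorithms with $o(d^2)$ bits. For a parameter on the unit sphere, the minimax quadratic risk tends to $1-q(\alpha)$, where
$$q'=(1-q)\chi(q),\qquad q(0)=0,\tag{1}$$
and $\chi$ is an explicit function of the observation model. No convexity or smoothness is assumed. The curve and the principle of the optimal algorithm belong to the physics papers cited above. Our contribution is the matching lower bound.

The proof bounds the information in any short summary of a batch by means of independent draws from the posterior, called replicas. This step is related to the pinning and correlation rounding lemmas (Montanari, 2008; Raghavendra and Tan, 2012). We also use a weak Gaussian side channel (Eldan, 2020; El Alaoui and Montanari, 2022) and the two-replica argument for random projections (Diaconis and Freedman, 1984). Replicas are a standard tool, and we claim no priority for their use in the noiseless model.

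Section 2 gives the model. Section 3 bounds the information retained from one batch, and Section 4 presents the optimal algorithm and the main theorems. Section 5 treats examples. All proofs are in Section 6.

## 2 Framework

The observations are pairs $(x_i,y_i)\in\mathbb R^d\times\mathbb R$, independent given $\theta$, with $\|\theta\|=1$. Information is measured in nats. We use three assumptions.

**(A1)** The $x_i$ have law $\mathcal N(0,I_d)$ and are independent of $\theta$. Given $x_i$ and $\theta$, the response $y_i$ has law $P(\cdot\mid\langle x_i,\theta\rangle)$, for a known kernel $P$ that does not depend on $d$.

**(A2)** If $V\sim\mathcal N(0,1)$ and $Y\sim P(\cdot\mid V)$, then $I_*:=I(V;Y)<\infty$.

**(A3)** We have $\theta=\xi/\|\xi\|$, where the coordinates of $\xi$ are independent with a known law $P_0$. This law is either standard Gaussian, or compactly supported with second moment 1 and not a point mass. If $\xi=0$, then $\theta$ is any fixed unit vector.

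Assumption (A2) holds whenever $Y$ takes finitely many values. It also holds when $Y$ is a square-integrable function of $V$ plus Gaussian noise. In (A3), the Gaussian case is the uniform law on the sphere, and the other case includes binary and sparse parameters.

An **$M$-bit algorithm** has a state $S_i\in\{0,1\}^M$. This state is an arbitrary measurable function of $i$, $S_{i-1}$, $(x_i,y_i)$ and a random seed independent of $\theta$ and of the data. The output $\widehat\theta_n$ is a function of $S_n$ and the seed. Computation is free, and the seed is not counted in the memory. A method that stores $o(d/\ln d)$ vectors with $O(\ln d)$ bits per coordinate has $M=o(d^2)$.

In the lower bounds we assume $\|\widehat\theta_n\|\le1$, since projection on the unit ball reduces the error.

## 3 Information retained by a subquadratic memory

For $q\in[0,1)$, let $U,W$ be independent standard Gaussians, and set
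$$V=\sqrt q\,U+\sqrt{1-q}\,W,\qquad Y\sim P(\cdot\mid V).$$
Here $U$ represents the part of $\langle x,\theta\rangle$ that can already be predicted, and $W$ the remainder. Define
$$a_q(U,Y)=\mathbb E[W\mid U,Y],\qquad \chi(q)=\mathbb E[a_q(U,Y)^2]\in[0,1],$$
and put $\chi(1)=0$. The function $\chi$ is locally Lipschitz on $[0,1)$, as shown in Section 6.1.

Write $\mathcal N$ for the standard Gaussian law and $\mathcal L$ for a law. We have $I(V;Y\mid U)=\mathbb E\,\mathrm{KL}(\mathcal L(W\mid U,Y)\,\|\,\mathcal N)$. Centering the conditional law gives
$$I(V;Y\mid U)=\tfrac12\chi(q)+\mathbb E\,\mathrm{KL}\big(\mathcal L(W-a_q\mid U,Y)\,\|\,\mathcal N\big).\tag{2}$$
An observation thus changes both the mean and the shape of the law of $W$. The next theorem says that a subquadratic memory retains only the first contribution.

Let $d\le M=o(d^2)$, and set
$$\mu=M/d^2,\qquad b=\lceil\mu^{1/10}d\rceil,\qquad\delta=b/d.\tag{3}$$
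Let $\theta$ have any law $\pi$ on the unit sphere, and let $Z$ be a batch of $b$ observations. Put $m=\mathbb E\theta$, $\bar\theta=\mathbb E[\theta\mid Z]$ and $C_Z=\operatorname{Cov}(\theta\mid Z)$. We call $\pi$ **regular** if
$$\mathbb E\|\bar\theta-m\|^2\le\delta^{1/4}\qquad\text{and}\qquad\mathbb E\operatorname{tr}(C_Z^2)\le1/b.$$

**Theorem 3.1.** *Assume (A1) and (A2). As $d\to\infty$, uniformly over regular laws $\pi$ and functions $S$ of $Z$ taking at most $2^M$ values,*
$$I(\theta;S)\le\frac b2\Big(\chi(\|m\|^2)+o(1)\Big).$$

Regularity will not be an assumption on the algorithm. We enforce it in Section 6.4 by revealing a negligible amount of side information.

## 4 The optimal algorithm with subquadratic memory

For $\gamma\ge0$ and $r\in\mathbb R$, let
$$\Lambda_\gamma(r)=\ln\int e^{rz-\gamma z^2/2}P_0(dz),\qquad f_\gamma=\Lambda_\gamma',\qquad F(\gamma)=\mathbb E\big[f_\gamma(\gamma\xi_1+\sqrt\gamma N)^2\big],$$
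where $N\sim\mathcal N$ is independent of $\xi_1$. Thus $f_\gamma$ is the posterior mean in a scalar Gaussian channel, and $1-F(\gamma)>0$ is its risk.

Let $\gamma(\cdot)$ be the solution, on its maximal interval $[0,\alpha_{\max})$, of
$$\gamma'=\frac{\chi(F(\gamma))}{1-F(\gamma)},\qquad\gamma(0)=0,\tag{4}$$
and put $q(\alpha)=F(\gamma(\alpha))$. For Gaussian $P_0$ we have $F(\gamma)=\gamma/(1+\gamma)$. In that case (4) becomes (1) and $\alpha_{\max}=\infty$.

The algorithm works in blocks of $\lceil\tau d\rceil$ observations, starting from $R_0=0\in\mathbb R^d$ and $\gamma_0=0$. After $j$ blocks, put $q_j=F(\gamma_j)$ and take the estimate
$$\theta^{(j)}=f_{\gamma_j}(R_j)/\sqrt d,$$
with $f_{\gamma_j}$ applied coordinatewise. Let $e_j=\theta^{(j)}/\|\theta^{(j)}\|$, or a uniformly random unit vector if $\theta^{(j)}=0$.

By truncating and rescaling $a_{q_j}$, choose a bounded function $\tilde a_j$ such that, at $q=q_j$,
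$$\mathbb E[\tilde a_j(U,Y)W]=\mathbb E[\tilde a_j(U,Y)^2]=:\chi_j\in[(1-\tau)\chi(q_j),\chi(q_j)].$$
With $u_i=\langle x_i,e_j\rangle$, the next block performs the update
$$\begin{aligned}
\gamma_{j+1}&=\gamma_j+\frac{\tau\chi_j}{1-q_j},\\
R_{j+1}&=R_j+\frac{\sum_i\tilde a_j(u_i,y_i)(x_i-u_ie_j)}{\sqrt{d(1-q_j)}}+(\gamma_{j+1}-\gamma_j)\sqrt d\,\theta^{(j)}.
\end{aligned}\tag{5}$$
The sum is accumulated one observation at a time. Coordinates are rounded to precision $d^{-10}$ and clipped at $d^{10}$. The algorithm therefore uses $O(d\ln d)$ bits, and $O(d)$ operations per observation when scalar functions have unit cost. By Gaussian integration by parts, $a_q$ is proportional to the derivative of a smoothed log-likelihood, so (5) is a mini-batch gradient method.

We denote by $\theta_n^\star$ the estimate available after $n$ observations.

**Theorem 4.1.** *Assume (A1) and (A3), and let $n/d\to\alpha<\alpha_{\max}$. If $\tau=\tau_d$ tends to 0 slowly enough, then*
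$$\mathbb E\|\theta_n^\star-\theta\|^2\longrightarrow1-q(\alpha).$$
*For Gaussian $P_0$, the convergence holds uniformly over fixed $\theta$ on the sphere.*

We fix such a sequence $\tau_d$. Our main result says that the error of $\theta_n^\star$ is asymptotically orthogonal to every vector computable with subquadratic memory.

**Theorem 4.2.** *Assume (A1) to (A3), and let $n/d\to\alpha<\alpha_{\max}$. For every sequence of algorithms with $o(d^2)$ bits,*
$$\mathbb E\langle\widehat\theta_n,\theta-\theta_n^\star\rangle^2\longrightarrow0,$$
*and*
$$\mathbb E\|\widehat\theta_n-\theta\|^2=1-q(\alpha)+\mathbb E\|\widehat\theta_n-\theta_n^\star\|^2+o(1).$$

Thus $1-q(\alpha)$ is the optimal Bayes risk in this class. For Gaussian $P_0$ it is also the minimax risk on the sphere. Moreover, every Bayes-optimal algorithm returns the same vector up to $o(1)$.

Noiseless linear regression violates (A2). A variant of the proof treats it for every sample size.

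**Theorem 4.3.** *Let $\theta$ be uniform on the sphere, $x_i\sim\mathcal N(0,I_d)$ and $y_i=\langle x_i,\theta\rangle$. There is an absolute constant $C$ with the following property. If $\eta:=((M+d)/d^2)^{1/4}\le1/C$, then for every $n$ and every $M$-bit algorithm,*
$$\mathbb E\|\widehat\theta_n-\theta\|^2\ge\exp\Big(-\big(1+C\eta\ln\tfrac1\eta\big)\frac nd-C\eta\Big).$$

The Kaczmarz method projects its iterate on each new hyperplane (Strohmer and Vershynin, 2009). Started at 0, it has risk $(1-1/d)^n$ in this model. Its exponent is therefore optimal, including the constant, for all algorithms with $o(d^2)$ bits.

## 5 Applications

In this section $\theta$ is uniform on the sphere.

### 5.1 Linear regression

Let $Y=V+\sigma N$ with $\sigma>0$. Then $\chi(q)=(1-q)/(1-q+\sigma^2)$. Integrating (1), the best subquadratic algorithm reaches risk $\varepsilon\in(0,1)$ at
$$\alpha_{\rm sub}(\varepsilon)=\sigma^2(1/\varepsilon-1)+\ln(1/\varepsilon).$$
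In this model, the stochastic Newton algorithm is recursive least squares. With initial matrix $d\sigma^2I_d$ it computes a ridge estimate, whose limiting risk solves $1/\varepsilon=1+\alpha/(\sigma^2+\varepsilon)$ (Tse and Hanly, 1999). It reaches risk $\varepsilon$ at
$$\alpha_{\rm Newton}(\varepsilon)=\sigma^2(1/\varepsilon-1)+1-\varepsilon.$$
The matrix therefore saves $d(\ln(1/\varepsilon)-1+\varepsilon)+o(d)$ observations, whatever the noise level. This saving occurs even though the population Hessian is the identity. No sketch with $o(d^2)$ bits recovers a positive fraction of it.

### 5.2 Logistic regression

Let $\mathbb P(Y=1\mid V)=p(V)$, where $p(v)=1/(1+e^{-\beta v})$ and $\beta>0$. Put $p_q(z)=\mathbb E\,p(z+\sqrt{1-q}\,W)$. Gaussian integration by parts gives
$$\chi(q)=(1-q)\,\mathbb E\left[\frac{(p_q')^2}{p_q(1-p_q)}(\sqrt q\,U)\right].$$
As $q\to1$, the expectation tends to the Fisher information $J=\beta^2\mathbb E[p(V)(1-p(V))]$. Hence $1-q(\alpha)\sim1/(J\alpha)$. Classical efficiency is recovered for large $\alpha$, and (1) gives the optimal risk before that regime.

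### 5.3 The perceptron

Let $Y=\operatorname{sign}V$, and let $\phi,\Phi$ be the Gaussian density and distribution function. Set $\kappa(z)=\phi(z)^2/(\Phi(z)\Phi(-z))$. Then, as $q\to1$,
$$\chi(q)=\mathbb E\,\kappa\big(U\sqrt{q/(1-q)}\big)\sim c\sqrt{1-q},\qquad c=\frac1{\sqrt{2\pi}}\int\kappa.$$
The optimal angular error is therefore equivalent to $2/(c\alpha)$ as $\alpha\to\infty$. With unrestricted memory it is equivalent to $1/(c\alpha)$ (Opper and Haussler, 1991; Barbier et al., 2019). The factor two of the optimal online rule of Kinouchi and Caticha is thus unavoidable below quadratic memory.

### 5.4 Phase retrieval

Let $Y=V^2+\sigma N$ with $\sigma>0$, or take any model satisfying (A2) with $\mathbb E[V\mid Y]=0$. Then $\chi(0)=0$, so $q\equiv0$ and $\theta_n^\star=0$. Theorem 4.2 gives $\mathbb E\langle\widehat\theta_n,\theta\rangle^2\to0$ for every finite $\alpha$.

In phase retrieval, spectral methods obtain positive correlation above a finite threshold (Mondelli and Montanari, 2019). Kovačević et al. (2026) separate one-pass stochastic gradient descent from full-batch methods in single-index models. Our result shows that failure at $n=O(d)$ is shared by every one-pass algorithm with $o(d^2)$ bits.

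## Conclusion

For Gaussian designs, a few stored vectors achieve everything that $o(d^2)$ bits can achieve at proportional sample sizes. Any further gain from a Newton algorithm requires a memory of order at least $d^2$. The exact risk with $cd^2$ bits, and its analogue for an unknown ill-conditioned design, are not determined here.

## 6 Proofs

### 6.1 Notations and preliminary facts

We write $\|\cdot\|_F$ and $\|\cdot\|_{op}$ for the Frobenius and operator norms. We use the chain rule, data processing and the following standard facts.

**(F1)** The Donsker–Varadhan inequality: $\mathrm{KL}(\lambda\|\lambda')\ge\int\varphi\,d\lambda-\ln\int e^\varphi d\lambda'$.

**(F2)** Relative entropy and mutual information are lower semicontinuous under weak convergence. Mutual information is the supremum of its values over finite partitions.

**(F3)** Let $\zeta$ be a random vector with finite fourth moment and $\mathcal H$ a sigma-field. Let $O_s=\sqrt s\,\zeta+N$, where $N$ is standard Gaussian and independent of both. With $C_s=\operatorname{Cov}(\zeta\mid\mathcal H,O_s)$,
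$$I(\zeta;O_s\mid\mathcal H)=\frac12\int_0^s\mathbb E\operatorname{tr}C_r\,dr,\qquad
\mathbb E\operatorname{tr}C_0-\mathbb E\operatorname{tr}C_s=\int_0^s\mathbb E\operatorname{tr}(C_r^2)\,dr.$$
See Guo et al. (2005, 2011) and Payaró and Palomar (2009).

We first check that (4) is well posed. We have $(1-q)(1-\chi(q))=\mathbb E\operatorname{Var}(V\mid U,Y)$. The variable $U/\sqrt{1-q}$ is an observation $O_s$ of $V$ with $s=q/(1-q)$. By (F3), the expected variance is Lipschitz in $s$, with constant at most $\mathbb EV^4=3$. So $\chi$ is locally Lipschitz on $[0,1)$.

Under (A3), the tilted variances satisfy $0\le\Lambda_\gamma''\le B$ for a constant $B$. Hence $f_\gamma$ is $B$-Lipschitz, and $F$ is $B^2$-Lipschitz by (F3). The right side of (4) is therefore locally Lipschitz.

### 6.2 Proof of Theorem 3.1

It suffices to treat an arbitrary sequence of pairs $(\pi,S)$ along which $\|m\|^2\to q\in[0,1]$. Let $X$ be the $b\times d$ design matrix. Put $e=m/\|m\|$, or any unit vector if $m=0$, and set
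$$u_i=\langle x_i,e\rangle,\qquad v_i=\langle x_i,\theta\rangle,\qquad\bar v_i=\langle x_i,\bar\theta\rangle=\mathbb E[v_i\mid Z].$$

Let $Z'$ be the batch without its first observation, and define
$$\Gamma=\mathbb E[(\theta-m)(\theta-m)^T\mid Z']=\mathbb E[C_Z+(\bar\theta-m)(\bar\theta-m)^T\mid Z'].$$
Regularity gives
$$\mathbb E\|\Gamma\|_F\le b^{-1/2}+\delta^{1/4}\longrightarrow0.\tag{6}$$
In particular $\operatorname{Var}\langle\theta,e\rangle\to0$, so $\langle\theta,e\rangle\to\sqrt q$ in probability.

**Step 1: reduction to replicas.** Let $k=\lceil\mu^{1/2}d\rceil$. Given $Z$, draw $\Theta=(\theta^1,\dots,\theta^k)$ independently from the posterior. Conditional independence gives
$$I(\Theta;Z\mid S)\le\sum_{j=1}^kI(\theta^j;Z\mid S)=k\big(I(\theta;Z)-I(\theta;S)\big).$$
The left side is at least $I(\Theta;Z)-M$. Hence
$$I(\theta;S)\le I(\theta;Z)-\frac1kI(\Theta;Z)+\frac Mk,\tag{7}$$
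and $M/k\le\mu^{2/5}b=o(b)$.

**Step 2: upper bound on $I(\theta;Z)$.** The pair $(v_1,y_1)$ has exactly the law of $(V,Y)$, so $I(\theta,x_1;y_1)=I_*$. The observations are independent given $\theta$. Therefore, for every $\pi$, regular or not,
$$I(\theta;Z)\le b\,I(\theta;y_1\mid x_1)=b\big(I_*-I(x_1;y_1)\big)\le b\big(I_*-I(u_1;y_1)\big).\tag{8}$$
Along our sequence, $(u_1,y_1)$ converges in law to $(U,Y)$, where $U=V$ if $q=1$. By (F2),
$$\limsup I(\theta;Z)/b\le I_*-I(U;Y)=I(V;Y\mid U).\tag{9}$$
If $q=1$, the right side is zero and the theorem follows. From now on $q<1$.

**Step 3: the rest of the batch does not help predict $v_1$.** We prove that
$$\bar v_1-\sqrt q\,u_1-\sqrt{1-q}\,a_q(u_1,y_1)\longrightarrow0\quad\text{in probability}.\tag{10}$$

Let $\pi'$ be the posterior given $Z'$. Draw $\vartheta,\vartheta'$ independently from $\pi'$, and independently of $x_1$. Then
$$\mathbb E[\langle\vartheta-m,\vartheta'-m\rangle^2\mid Z']=\|\Gamma\|_F^2.$$
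By (6), the Gram matrix of $(e,\vartheta,\vartheta')$ converges in probability to the covariance of $(U,V,V')$. Here $V'=\sqrt q\,U+\sqrt{1-q}\,W'$, with $W'$ a new independent standard Gaussian. This covariance is invertible, so
$$(u_1,\langle x_1,\vartheta\rangle,\langle x_1,\vartheta'\rangle)\longrightarrow(U,V,V')$$
in total variation. Likewise $(u_1,v_1,y_1)\to(U,V,Y)$ in total variation.

For a function $\Psi(u,v)$, set
$$\mathcal A\Psi=\int\Psi(u_1,\langle x_1,\vartheta\rangle)\,\pi'(d\vartheta).$$
Suppose that $\mathbb E[\Psi(U,V)\mid U]=0$. If $\Psi$ is bounded, then
$$\mathbb E(\mathcal A\Psi)^2\longrightarrow\mathbb E[\Psi(U,V)\Psi(U,V')]=0.$$
If only $|\Psi(u,v)|\le\psi(v)$ with $\mathbb E\psi(V)<\infty$, we still have $\mathbb E|\mathcal A\Psi|\to0$. Indeed, apply the bounded case to $\Psi\mathbf 1_{\psi\le K}$ minus its conditional mean given $U$. The remainder contributes at most $2\mathbb E[\psi(V)\mathbf 1_{\psi(V)>K}]+o(1)$, and we let $K\to\infty$.

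Let $\nu$ be the law of $Y$. By (A2), $P(dy\mid v)=p(y\mid v)\nu(dy)$ for almost every $v$, with $\mathbb E\,p(y\mid V)=1$ for $\nu$-almost every $y$. For bounded $\varphi$, put
$$\widehat\varphi(U,Y)=\mathbb E[\varphi(V)\mid U,Y],\qquad\Psi_y(u,v)=\big(\varphi(v)-\widehat\varphi(u,y)\big)p(y\mid v).$$
The preceding paragraph applies to $\Psi_y$ for almost every $y$, and $\mathbb E|\mathcal A\Psi_y|\le2\|\varphi\|_\infty$. Bayes' formula and dominated convergence give
$$\mathbb E\big|\mathbb E[\varphi(v_1)\mid Z]-\widehat\varphi(u_1,y_1)\big|=\int\mathbb E|\mathcal A\Psi_y|\,\nu(dy)\longrightarrow0.$$
Take for $\varphi$ the identity clipped to $[-K,K]$. Clipping changes each of $\mathbb E[v_1\mid Z]$ and $\mathbb E[V\mid U,Y]$ by at most $\mathbb E|V-\varphi(V)|$ in $L^1$. Using the convergence in total variation and letting $K\to\infty$ proves (10).

**Step 4: centered replicas are nearly orthogonal.** Let $\Xi$ be the $d\times k$ matrix with columns $\theta^j-\bar\theta$. Put $s=(1-\|\bar\theta\|^2)^{1/2}$, which tends to $\sqrt{1-q}$ in probability.

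Given $Z$, each off-diagonal entry of $\Xi^T\Xi$ has second moment $\operatorname{tr}(C_Z^2)$. The diagonal entries equal $s^2-2\langle\theta^j-\bar\theta,\bar\theta\rangle$. By regularity,
$$\mathbb E\|\Xi^T\Xi-s^2I_k\|_F^2\le k^2/b+4k/\sqrt b.$$
Let $Q_0$ be a polar factor of $\Xi$, with orthonormal columns. Apply $(\sqrt\lambda-s)^2\le|\lambda-s^2|$ to the eigenvalues of $\Xi^T\Xi$. The Cauchy–Schwarz inequality yields
$$\mathbb E\|\Xi-sQ_0\|_F^2\le k\big(k/b+4/\sqrt b\big)^{1/2}.$$

We need a frame that depends on $\Theta$ alone. Let $\widehat\Xi$ be obtained by centering the replicas at their empirical mean, so that $\mathbb E\|\Xi-\widehat\Xi\|_F^2\le1$. Let $Q$ be a measurable choice of polar factor of $\widehat\Xi$, with orthonormal columns. It minimizes $\|\widehat\Xi-sQ\|_F$ among such matrices. Hence
$$\|\Xi-sQ\|_F\le\|\Xi-sQ_0\|_F+2\|\Xi-\widehat\Xi\|_F.$$
Since $\|X\|_{op}^2=O_P(d)$ and $\mu\ge1/d$,
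$$\frac{\|X\Xi-sXQ\|_F^2}{bk}=O_P\left(\frac{\sqrt{k/b}+b^{-1/4}+k^{-1}}{\delta}\right)=O_P(\mu^{1/10}).\tag{11}$$

**Step 5: lower bound on $I(\Theta;Z)$.** Fix a Borel map $c:\mathbb R^2\to\{1,\dots,L\}$, and let $\omega_i=c(u_i,y_i)$. Then
$$I(\Theta,\omega;X)\le I(\Theta;Z)+b\ln L.$$
The marginal law of $X$ is standard Gaussian. Multiplication by a fixed matrix with $k$ orthonormal columns maps this law to $\mathcal N^{\otimes bk}$. Data processing therefore gives
$$I(\Theta,\omega;X)\ge\mathbb E\,\mathrm{KL}\big(\mathcal L(XQ\mid\Theta,\omega)\,\|\,\mathcal N^{\otimes bk}\big).$$

Let $(\mathbf i,\mathbf j)$ be an independent uniform index and $T=(XQ)_{\mathbf{ij}}$. Relative entropy with respect to a product law is at least the sum of the marginal relative entropies. By this fact and convexity, the last display is at least
$$bk\,\mathbb E\,\mathrm{KL}\big(\mathcal L(T\mid\omega_{\mathbf i})\,\|\,\mathcal N\big).$$

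Each $(\theta^j,Z)$ has the law of $(\theta,Z)$, and the observations are exchangeable. So $((X\Xi)_{\mathbf{ij}},\omega_{\mathbf i})$ has the law of $(v_1-\bar v_1,\omega_1)$. By (10) and (11), $(T,\omega_{\mathbf i})$ converges in law to $(W-a_q(U,Y),c(U,Y))$.

Now use $k\to\infty$, apply (F2), and take the supremum over $c$. With (2), this gives
$$\liminf\frac{I(\Theta;Z)}{bk}\ge I(V;Y\mid U)-\tfrac12\chi(q).$$
Substituting this bound and (9) into (7) proves the theorem. ∎

### 6.3 Proof of Theorem 4.1

First fix $\tau$ and a number of blocks. We show by induction that
$$R_j=\gamma_j\xi+\sqrt{\gamma_j}\,N_j+o_P(\sqrt d),\tag{12}$$
where $N_j$ is a standard Gaussian vector independent of $\xi$, and the remainder is measured in Euclidean norm. This is clear for $j=0$.

Assume (12). Since $f_{\gamma_j}$ is Lipschitz and $\mathbb E\|\theta-\xi/\sqrt d\|^2\to0$, the law of large numbers gives
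$$\langle\theta^{(j)},\theta\rangle-q_j\to0,\qquad\|\theta^{(j)}\|^2-q_j\to0.\tag{13}$$
Thus $r:=\langle e_j,\theta\rangle\to\sqrt{q_j}$ and $\theta^{(j)}=\sqrt{q_j}\,e_j+o_P(1)$. If $q_j=0$, then $\gamma_j=0$ and $\theta^{(j)}=0$, and these statements follow from the random choice of $e_j$.

Write $\theta=re_j+\sqrt{1-r^2}\,\zeta$, and put $w_i=\langle x_i,\zeta\rangle$ and $a_i=\tilde a_j(u_i,y_i)$. Given $\xi$ and the past, the triples $(u_i,w_i,y_i)$ are independent. Their common law tends to that of $(U,W,Y)$ in total variation, in probability. Since $\tilde a_j$ is bounded, both $\sum_ia_iw_i$ and $\sum_ia_i^2$ equal $\tau d\chi_j+o_P(d)$.

The components of the $x_i$ orthogonal to $e_j$ and $\zeta$ are conditionally independent of these triples. After adding two independent Gaussian coordinates, we obtain
$$\sum_ia_i(x_i-u_ie_j)=\tau d\chi_j\,\frac{\theta-\theta^{(j)}}{\sqrt{1-q_j}}+\sqrt{\tau d\chi_j}\,N+o_P(d),$$
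where $N$ is standard Gaussian and independent of $\xi$ and the past. Substitution in (5) proves (12) for $j+1$. The rounding and clipping errors are negligible.

We have $\|\sum_ia_i(x_i-u_ie_j)\|\le\|X\|_{op}(\sum_ia_i^2)^{1/2}$, where $X$ is the design matrix of the block. Thus $\|R_j\|/\sqrt d$ is bounded in $L^4$. Consequently (12) holds in $L^2$ and (13) holds in $L^1$.

The recursion for $\gamma_j$ is an Euler scheme for (4) with local error $O(\tau^2)$. Hence $\gamma_j=\gamma(j\tau)+O(\tau)$ on compact subintervals of $[0,\alpha_{\max})$. A diagonal choice of $\tau_d$ makes this error, and those in (12) and (13), vanish uniformly over the blocks up to time $n$. The risk limit follows from (13).

For Gaussian $P_0$, $f_\gamma(r)=r/(1+\gamma)$. The same proof then applies uniformly to every fixed $\theta$, with $\xi$ replaced by $\sqrt d\,\theta$. ∎

### 6.4 Proof of Theorem 4.2

Run the given algorithm and algorithm (5) together, and freeze both at time $n$. Their joint memory $M$ satisfies $d\le M=o(d^2)$. Define $b,\delta$ by (3), and let $T=\lceil n/b\rceil$.

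Let $\mathcal H_t$ be generated by the seeds and the joint states at times $b,2b,\dots,tb$. Draw $s$ uniformly from $[0,\sqrt\delta\,d]$, and let $O_s=\sqrt s\,\theta+N$, with independent randomness. Put
$$\mathcal F_t=\sigma(\mathcal H_t,s,O_s),\qquad m_t=\mathbb E[\theta\mid\mathcal F_t].$$
All the errors $o(1)$ below are uniform in $t\le T$.

**The posteriors are regular.** Let $Z$ be batch $t+1$. The second identity in (F3) gives
$$\mathbb E\operatorname{tr}\big(\operatorname{Cov}(\theta\mid\mathcal F_t,Z)^2\big)\le\frac1{\sqrt\delta\,d}=\frac{\sqrt\delta}b,\tag{14}$$
and the same bound holds without $Z$.

Write $O=O_{\sqrt\delta d}$. The first identity in (F3) gives
$$\begin{aligned}
\mathbb E\big\|\mathbb E[\theta\mid\mathcal F_t,Z]-m_t\big\|^2
&=\frac2{\sqrt\delta\,d}\big(I(\theta;O\mid\mathcal H_t)-I(\theta;O\mid\mathcal H_t,Z)\big)\\
&=\frac{2I(Z;O\mid\mathcal H_t)}{\sqrt\delta\,d}\le2I_*\sqrt\delta,
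\end{aligned}$$
where we used data processing and (8). By Markov's inequality, $\mathcal L(\theta\mid\mathcal F_t)$ is regular with probability $1-o(1)$.

**Upper bound on the information.** Given $\mathcal F_t$, the next state is a function of $Z$, and $Z$ follows (A1) with prior $\mathcal L(\theta\mid\mathcal F_t)$. We apply Theorem 3.1 when this prior is regular, and (8) otherwise. Since $I(\theta;\mathcal F_0)\le\sqrt\delta\,d/2$, the chain rule gives
$$\frac1dI(\theta;\mathcal F_t)\le\frac\delta2\sum_{l<t}\mathbb E\,\chi(\|m_l\|^2)+o(1).\tag{15}$$

**Lower bound on the information.** Let $(R,\gamma)$ be the current pair $(R_j,\gamma_j)$ at time $tb$. Put
$$z_t=f_\gamma(R)/\sqrt d,\qquad D_t=\mathbb E\|m_t-z_t\|^2.$$
We have $I(\theta;\mathcal F_t)=I(\xi;\mathcal F_t)$. Apply (F1) to the posterior and prior of $\xi$, with the test function $\langle R+w,\xi\rangle-\gamma\|\xi\|^2/2$, where $w$ is $\mathcal F_t$-measurable. Since $\Lambda_\gamma''\le B$,
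$$I(\theta;\mathcal F_t)\ge\mathbb E\Big[\langle R,\xi\rangle-\frac\gamma2\|\xi\|^2-\sum_{i=1}^d\Lambda_\gamma(R^{(i)})\Big]+\mathbb E\Big[\langle w,\xi-f_\gamma(R)\rangle-\frac B2\|w\|^2\Big],$$
where $R^{(i)}$ denotes a coordinate of $R$.

By (12) in $L^2$, the first expectation is $d\,\mathcal I(\gamma)+o(d)$, where $\mathcal I(\gamma)=I(\xi_1;\sqrt\gamma\,\xi_1+N)$. Fact (F3) gives $\mathcal I'=(1-F)/2$. By (4),
$$\mathcal I(\gamma)=\frac12\int_0^{t\delta}\chi(q(a))\,da+o(1).$$
Choose $w=(\mathbb E[\xi\mid\mathcal F_t]-f_\gamma(R))/B$. The second expectation is then $dD_t/(2B)+o(d)$. Comparison with (15) yields
$$D_t\le B\delta\sum_{l<t}\mathbb E\big[\chi(\|m_l\|^2)-\chi(q(l\delta))\big]+o(1).\tag{16}$$

**End of the proof.** By (13), both $\|z_t\|^2-q(t\delta)$ and
$$\langle m_t-z_t,z_t\rangle=\mathbb E[\langle\theta-z_t,z_t\rangle\mid\mathcal F_t]$$
tend to zero in $L^1$. Expanding $\|m_t\|^2$ around $z_t$ gives
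$$\mathbb E\big|\|m_t\|^2-q(t\delta)\big|\le D_t+o(1).$$

The values $q(t\delta)$ stay away from 1, and $\chi$ is bounded and locally Lipschitz. So there is a constant $K$ such that $|\chi(x)-\chi(q(t\delta))|\le K|x-q(t\delta)|$ for all $x\in[0,1]$. Inequality (16) becomes
$$D_t\le BK\delta\sum_{l<t}D_l+o(1).$$
Since $T\delta\to\alpha$, Gronwall's lemma gives $D_T\to0$.

Finally, $z_T=\theta_n^\star$, and $\widehat\theta_n$ is $\mathcal F_T$-measurable with norm at most 1. By (14) without $Z$,
$$\mathbb E\langle\widehat\theta_n,\theta-\theta_n^\star\rangle^2\le2\,\mathbb E\|\operatorname{Cov}(\theta\mid\mathcal F_T)\|_{op}+2D_T\longrightarrow0.$$
Also $\mathbb E\langle\theta_n^\star,\theta-\theta_n^\star\rangle\to0$ by (13). Expanding $\|\widehat\theta_n-\theta\|^2$ around $\theta_n^\star$ proves the second assertion. ∎

### 6.5 Proof of Theorem 4.3

By conditioning on the seed, we may assume that the algorithm is deterministic. We run it on the responses $y_i=\langle x_i,\theta\rangle+\sigma N_i$, with $0<\sigma\le1$, and prove the bound uniformly in $\sigma$.

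This suffices for the following reason. A noiseless observation has a density on $\mathbb R^{d+1}$. By continuity of translations in $L^1$, each of the finitely many finite-valued transition maps gives the same answer with and without noise, with probability tending to 1 as $\sigma\to0$. The risks therefore converge.

**An entropy bound.** Under the uniform law, the projection $r$ of $\theta$ on a unit vector has density at most $\sqrt d\,(1-r^2)^{(d-3)/2}$. Any law on $[-1,1]$ has differential entropy at most $\ln2$. Project on the direction of the posterior mean and apply Jensen's inequality. For every sigma-field $\mathcal F$, this gives
$$I(\theta;\mathcal F)\ge\frac{d-3}2\,\mathbb E\ln\frac1{\operatorname{tr}\operatorname{Cov}(\theta\mid\mathcal F)}-\ln(2\sqrt d).\tag{17}$$

**Construction.** Set $b=\lceil\eta d\rceil$ and $k=\lceil\eta^2d\rceil$. Then $M/k\le\eta b$ and $1/\eta\le k\le b$. We construct increasing sigma-fields $\mathcal F_t$ with the following properties:

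- $\mathcal F_t$ contains the state after $t$ batches of size $b$.
- Given $\theta$, it is independent of the later batches.
- It determines a center $c_t$ and a radius $\rho_t$ such that $\|\theta-c_t\|^2+\sigma^2\le\rho_t^2$.

We start with trivial $\mathcal F_0$, $c_0=0$ and $\rho_0=2$.

**Revealing replicas.** In this paragraph and the next, all informations are conditional on $\mathcal F_t$. Let $Z=(X,y)$ be the next batch. Comparing the law of each response with $\mathcal N(\langle x_i,c_t\rangle,\rho_t^2)$ gives
$$I(\theta;Z)\le b\,\mathbb E\ln(\rho_t/\sigma).$$
Put $\theta^0=\theta$, and draw $\theta^1,\dots,\theta^k$ independently from $\mathcal L(\theta\mid\mathcal F_t,Z)$. Let $\Delta_j$ be the distance from $\theta^j$ to the affine hull of $\theta^0,\dots,\theta^{j-1}$.

Given $\mathcal F_t$ and $\theta^0$, the matrix $\widetilde X=[X,(y-X\theta^0)/\sigma]$ is standard Gaussian. Let $H$ have columns $((\theta^0-\theta^j)/\sigma,1)$ for $1\le j\le k$. Column $j$ of $\widetilde XH$ is $(y-X\theta^j)/\sigma$, which is marginally standard Gaussian. Fact (F1), with test function $-\|\widetilde XH\|_F^2/2$, gives
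$$\begin{aligned}
I(\theta^1,\dots,\theta^k;Z\mid\theta^0)&\ge-\frac{kb}2+\frac b2\,\mathbb E\ln\det(I_k+H^TH)\\
&\ge-\frac{kb}2+\frac b2\sum_{j=1}^k\mathbb E\ln(1+\Delta_j^2/\sigma^2).
\end{aligned}$$
The second line follows from Gram–Schmidt applied to the columns of $H$ stacked on $I_k$.

By the chain rule and conditional independence given $Z$,
$$\sum_{j=1}^kI(\theta^j;\theta^0,\dots,\theta^{j-1})=kI(\theta;Z)-I(\theta^1,\dots,\theta^k;Z\mid\theta^0).$$
Adding the new state $S$ to the second argument of every term increases this sum by at most $M$.

We combine these bounds, average over $j$, and use the exchangeability of $\theta^0,\dots,\theta^k$. For some $j\le k$,
$$I(\theta;\theta^1,\dots,\theta^j,S)\le b\,\mathbb E\ln(\rho_t/\varrho)+\frac b2+\eta b.\tag{18}$$
Here $\varrho^2=\sigma^2+\operatorname{dist}(\theta,A)^2$, and $A$ is the affine hull of $\theta^1,\dots,\theta^j$. We reveal these replicas and $S$.

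**Updating the center.** Reveal also the integer
$$l=\max\{0,\lfloor\eta^{-1}\ln(\rho_t/\varrho)\rfloor-1\},$$
and set $\rho_{t+1}=\rho_te^{-\eta l}$. If $l=0$, keep $c_{t+1}=c_t$.

If $l>0$, then $\varrho\le e^{-\eta}\rho_{t+1}$. The projection of $\theta$ on $A$ lies within $\rho_t$ of the projection of $c_t$. This ball in $A$ has an $\eta\rho_{t+1}$-net of size at most $(3e^{\eta l}/\eta)^k$. Reveal the net point closest to $\theta$, and call it $c_{t+1}$. Then
$$\|\theta-c_{t+1}\|^2+\sigma^2\le(e^{-2\eta}+\eta^2)\rho_{t+1}^2\le\rho_{t+1}^2.$$
This completes the construction of $\mathcal F_{t+1}$.

The entropy of $l$ is at most $1+\mathbb El$. The net point costs at most $k\ln(3/\eta)+k\eta\,\mathbb El$. Moreover $\ln(\rho_t/\varrho)\le\eta l+2\eta$. With (18), the information gained in this batch is at most
$$\frac b2+3\eta b+k\ln\frac3\eta+1+3b\,\mathbb E\ln\frac{\rho_t}{\rho_{t+1}}.$$

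**Summation.** Freeze the algorithm at time $n$. Let $T=\lceil n/b\rceil$ and $J=I(\theta;\mathcal F_T)$. The last terms telescope, so for an absolute constant $C_1$,
$$J\le(n+b)\Big(\frac12+C_1\eta\ln\frac1\eta\Big)+3b\,\mathbb E\ln\frac2{\rho_T}.$$
This is finite because $\rho_T\ge\sigma$.

Since $\operatorname{tr}\operatorname{Cov}(\theta\mid\mathcal F_T)\le\rho_T^2$, inequality (17) bounds the last term by $C_2\eta(J+d)$. For small $\eta$, rearranging gives
$$J\le\Big(1+C_3\eta\ln\frac1\eta\Big)\frac n2+C_3\eta d.$$
The risk is at least $\mathbb E\operatorname{tr}\operatorname{Cov}(\theta\mid\mathcal F_T)$. By (17) and Jensen's inequality, it is therefore at least
$$\exp\left(-\frac{2J+2\ln(2\sqrt d)}{d-3}\right).$$
Since $\eta\ge d^{-1/4}$, this is the announced bound. ∎
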